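\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\power}[2]{#1[\![ #2 ]\!]}
\newcommand{\laurent}[2]{#1(\!( #2 )\!)}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

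\begin{document}

\title{A dynamical Mordell-Lang theorem for vector groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the set of times at which an orbit visits a subvariety, for
an arbitrary endomorphism of $\Ga^g$ in characteristic $p$.  The answer
is the one conjectured by Ghioca and Scanlon, except possibly when the
differential has both a root of unity and a transcendental element
among its eigenvalues.  In particular their conjecture holds for every
$t$-module.  In the remaining case one further kind of set is needed,
and we show that it suffices.
\end{abstract}

\maketitle

\section{Introduction and statement of results} \label{S:intro}

This paper solves the dynamical Mordell-Lang problem for systems of
additive polynomials over a field of positive characteristic.  No
condition is placed on the dimension, the degree, the field of
definition or the subvariety.

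Let $\Phi$ be a self-map of a variety, $x$ a point and $X$ a closed
subvariety.  The \emph{return set} is
\[
  S(\Phi,x,X) := \{ n \in \NN : \Phi^n(x) \in X \}.
\]
In characteristic zero it is conjectured to be a finite union of
arithmetic progressions.  In characteristic $p$ this fails even for
linear maps, where H.~Derksen \cite{der} showed that return sets are
\emph{$p$-normal}, in a sense recalled below.  D.~Ghioca and T.~Scanlon
conjectured that all return sets are $p$-normal
\cite[Conj.~13.2.0.1]{bgt}.  J.~Xie and S.~Yang \cite{xy} disproved this
in general, and G.~Gao and Yang \cite{gy} have recently found the return
set $\{p^a+p^{p^a} : a \in \NN\}$.  The problem of describing return
sets \cite[\S 4]{xie} is open for most maps whose iterates have
unbounded degree.

\begin{notation}
Let $K$ be an algebraically closed field of characteristic $p>0$, and
let $\NN = \{0,1,2,\dots\}$.  We write $\tau$ for the $p$-th power map,
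so that $\tau a = a^p\tau$.  The endomorphisms of the algebraic group
$\Ga^g$ are the matrices $\Phi \in \Mat_g(K\{\tau\})$ of polynomials in
$\tau$.  The constant term $d\Phi \in \Mat_g(K)$ is the differential of
$\Phi$.

Below, $q$ is a power of $p$ and $s \geq 0$.  A \emph{$p$-normal subset
of $\ZZ^m$} is a finite union of subsets of $\ZZ^m$ of the form
\[
  \{ c_0 + q^{k_1}c_1 + \dots + q^{k_s}c_s : k_i \in \NN \} + H,
\]
with $c_i \in \QQ^m$ and $H$ a subgroup of $\ZZ^m$.  For
$c_0,\dots,c_s \in \QQ$, consider the equation
\begin{equation} \label{E:pset}
  n = c_0 + c_1q^{k_1} + \dots + c_sq^{k_s}.
\end{equation}
The set of $n \in \NN$ for which it has a solution $k \in \NN^s$ is a
\emph{$p$-set}.  Given also a $p$-normal subset $\cN$ of $\ZZ^{1+s}$,
the set of $n \in \NN$ for which it has a solution $k \in \NN^s$ with
$(n,k_1,\dots,k_s) \in \cN$ will be called a \emph{constrained $p$-set}.
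Every $p$-set is one, and so is $\{p^a+p^{p^a} : a \in \NN\}$.  A subset
of $\NN$ is \emph{$p$-normal} if, up to a finite set, it is a finite
union of arithmetic progressions and $p$-sets.
\end{notation}

Our main result is as follows.

\begin{theorem} \label{T:main}
Let $\Phi$ be an endomorphism of $\Ga^g$ over $K$, let $x \in K^g$, and
let $X \subseteq \Ga^g$ be a closed subvariety.  Put $S = S(\Phi,x,X)$.
\begin{enumerate}
\item[(a)] Up to a finite set, $S$ is a finite union of arithmetic
  progressions and constrained $p$-sets.
\item[(b)] If every eigenvalue of $d\Phi$ is algebraic over $\FF_p$,
  then $S$ is $p$-normal.
\item[(c)] If no eigenvalue of $d\Phi$ is a root of unity, then $S$ is
  $p$-normal.
\end{enumerate}
\end{theorem}

The constraints in (a) cannot be omitted; see Example~\ref{Ex:tower}.
For a $t$-module in the sense of G.~Anderson \cite{and}, the
differential of the action of $t$ has a single eigenvalue, so one of (b)
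and (c) applies.

\begin{corollary}
The conjecture of Ghioca and Scanlon holds for the action of $t$ on any
$t$-module, abelian or not, of generic or special characteristic.
\end{corollary}

Linear maps are covered by \cite{der}, and maps of bounded degree by
\cite{xy}.  Ghioca and T.~Tucker \cite{gt} applied Skolem's method to
cyclic submodules of products of Drinfeld modules of generic
characteristic.  Yang \cite{yang} treated totally inseparable liftings
of Frobenius on projective space.  When $\Phi$ is defined over a finite
field, one has the isotrivial Mordell-Lang theorem of R.~Moosa and
Scanlon \cite{ms}, in its extension by Ghioca \cite{gh08}.  For
semiabelian varieties there are partial results \cite{gh19,cgsz,gy}, and
the general case leads to unsolved polynomial-exponential equations in
characteristic zero \cite{cgsz}.

The equations that arise for vector groups are in characteristic $p$.
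They are solved by the following theorem of Derksen and D.~Masser.

\begin{theorem}[\cite{dm}] \label{T:DM}
Let $u_1,\dots,u_m$ be linear recurrence sequences, indexed by $\ZZ$,
with values in a field of characteristic $p$.  Then the solutions of
$u_1(k_1)+\dots+u_m(k_m)=0$ form a $p$-normal subset of $\ZZ^m$.
\end{theorem}

The same holds for a finite system of such equations, since they can be
combined into one by using the powers of an indeterminate.

The reduction to Theorem~\ref{T:DM} takes place over a local field.  In
\S\ref{S:formal} we determine the zeros of a power series on a compact
subgroup of a formal group defined over a finite field.  The formal
groups attached to $\Phi$ need not descend to a finite field together
with their endomorphism.  This is the main difficulty, and it is dealt
with in \S\ref{S:descent}.  We put orbits into a suitable local form in
\S\ref{S:orbits}, prove Theorem~\ref{T:main} in \S\ref{S:return}, and
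give examples in \S\ref{S:ex}.

\section{Zeros of power series on formal groups} \label{S:formal}

The result of this section is an analytic version of the description by
$F$-sets in \cite{ms}.  The use of Frobenius to force a translate of a
subvariety to be constant goes back to D.~Abramovich and J.~F.~Voloch
\cite{av}.  It was combined with compactness, for formal groups over
local fields, by P.~Ziegler \cite[\S 5.1]{zie}.

Let $\FF$ be a field with $q$ elements, $\OO = \power{\FF}{\pi}$,
$\fm = \pi\OO$ and $L = \laurent{\FF}{\pi}$.  Let $\OO_\infty$ and
$L_\infty$ be the perfect closures.  Let $R$ be the completion of
$\OO_\infty$, with maximal ideal $\fm_R$.  Exponents on $\fm$ and
$\fm_R$ denote Cartesian powers.

Fix integers $r,d,c \geq 0$ and variables $Y=(Y_1,\dots,Y_r)$,
$U=(U_1,\dots,U_d)$, and put $V = \pi^{-c}U$.  We regard the elements of
$\power{\OO}{Y,V}$ as functions of $(Y,U)$ on
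\[
  B := \fm_R^r \times (\pi^c\fm_R)^d.
\]
We make $B$ a group, written additively, by the law $y+y'$ in the first
$r$ coordinates and $u+u'+uu'$ in the last $d$.  Translation by a point
of $B(\OO)$, i.e.\ a point with coordinates in $\OO$, preserves
$\power{\OO}{Y,V}$.  Let $F$ be the endomorphism of $B$ that raises all
coordinates to the $q$-th power.

Each $f \in \power{\OO}{Y,V}$ is uniquely a convergent sum
\[
  f = \sum_{\alpha \in \ZZ} \pi^\alpha f_\alpha, \qquad
  f_\alpha \in \power{\FF}{Y,U}.
\]
We call the $f_\alpha$ the \emph{components} of $f$.

\begin{lemma} \label{L:comp}
For $k$ sufficiently large, a point $b \in B$ with coordinates in
$\power{\FF}{\pi^{q^k}}$ is a zero of $f$ if and only if it is a zero of
every component of $f$.
\end{lemma}

\begin{proof}
Let $f_{j,k}$ be the sum of the $\pi^\alpha f_\alpha$ with
$\alpha \equiv j \pmod{q^k}$.  Then
$f_{j,k}(b) \in \pi^j\laurent{\FF}{\pi^{q^k}}$, so $f(b)=0$ implies
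$f_{j,k}(b)=0$ for all $j$.  The ideals $(f_{j,k})_j$ of
$\power{\OO}{Y,V}$ increase with $k$ and hence stabilize.  The stable
ideal is closed, so it contains
$\pi^\alpha f_\alpha = \lim_k f_{\alpha,k}$.  This gives one
implication, and the other is clear.
\end{proof}

For the rest of the section, $Z \subseteq B$ is the zero set of an ideal
of $\power{\OO}{Y,V}$.

\begin{lemma} \label{L:release}
Let $a,b \in B(\OO_\infty)$.  If $b+F^ka \in Z$ for infinitely many
$k \geq 0$, then $b+F^ka \in Z$ for every $k \in \ZZ$ such that
$F^ka \in B$.
\end{lemma}

\begin{proof}
Replace $\OO$ by some $\OO^{1/p^e}$, so that $a,b \in B(\OO)$, and
translate so that $b=0$.  Now use Lemma~\ref{L:comp} and the identity
$f_\alpha(F^ka) = f_\alpha(a)^{q^k}$.
\end{proof}

Let $\Gamma \subseteq B(\OO)$ be a closed subgroup that contains
$F\Gamma$ with finite index.  The subgroups $F^k\Gamma$ form a basis of
neighborhoods of $0$ in the compact group $\Gamma$.  An \emph{$F$-set}
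is a set
\begin{equation} \label{E:Fset}
  \{ b_0 + F^{k_1}b_1 + \dots + F^{k_s}b_s : k_i \in \NN \} + \Delta,
\end{equation}
where $b_i \in \Gamma$ and $\Delta \subseteq \Gamma$ is a closed
$F$-stable subgroup.

\begin{theorem} \label{T:formal}
The set $Z \cap \Gamma$ is a finite union of $F$-sets.
\end{theorem}

\begin{proof}
Choose finitely many equations for $Z$.  For $a \in \Gamma$, let
$\fa_a \subseteq \power{\FF}{Y,U}$ be generated by the components of
their translates by $a$.  By Lemma~\ref{L:comp}, for all large $k$,
\begin{equation} \label{E:germ}
  Z \cap (a+F^k\Gamma) = a + F^k\bigl(Z(\fa_a) \cap \Gamma\bigr).
\end{equation}
By compactness we may therefore assume that $Z = Z(\fa)$ for an ideal
$\fa \subseteq \power{\FF}{Y,U}$.  By Noetherian induction we may assume
the theorem for all strictly larger ideals.

We have $\fa \subseteq \fa_a$, because $a \equiv 0 \pmod \pi$.  Let
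$\Delta$ be the set of $a \in \Gamma$ with $\fa_a = \fa$.  These are the
$a$ whose translation maps $\fa\power{\OO}{Y,U}$ into itself.  So
$\Delta$ is a closed submonoid of a compact group, hence a subgroup, and
$Z+\Delta = Z$.  It is $F$-stable, since replacing $a$ by $Fa$ only
replaces $\pi$ by $\pi^q$ in the translated equations.

The set $\Gamma' = \Gamma \setminus (\Delta+F\Gamma)$ is compact, open
and disjoint from $\Delta$.  By \eqref{E:germ} and induction,
$Z \cap \Gamma'$ is a finite union of $F$-sets $\Sigma_j$.  Since
$\bigcap_k (\Delta+F^k\Gamma) = \Delta$, every point of
$\Gamma \setminus \Delta$ is of the form $\delta+F^k\gamma$ with
$\delta \in \Delta$ and $\gamma \in \Gamma'$.  Such a point lies in $Z$
exactly when $\gamma$ does.  Thus
\[
  Z \cap \Gamma = (Z \cap \Delta) \cup
  \bigcup_j \bigcup_{k \geq 0} (\Delta + F^k\Sigma_j),
\]
and $Z \cap \Delta$ is either empty or $\Delta$.  Let $\Sigma_j$ be
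given by $b_0,\dots,b_s$ and $\Delta_j$.  For $\delta \in \Delta$ and
$\delta' \in \Delta_j$, the point
\[
  \delta + F^kb_0 + F^{k_1}b_1 + \dots + F^{k_s}b_s + F^{k'}\delta'
\]
lies in $Z$ whenever $k_1,\dots,k_s,k' \geq k \geq 0$.  Applying
Lemma~\ref{L:release} to one exponent at a time, we see that it lies in
$Z$ for all non-negative exponents.  So $\bigcup_k(\Delta+F^k\Sigma_j)$
is contained in a single $F$-set inside $Z$, with subgroup
$\Delta+\Delta_j$.
\end{proof}

\section{Inseparable isogenies and descent} \label{S:descent}

The ring of twisted Laurent series
$\cR := \bigcup_e \laurent{\OO^{1/p^e}}{\tau}$ acts on $\fm_R$.  Fix
\begin{equation} \label{E:T}
  T \in \Mat_h(\power{\OO}{\tau}) \cap \GL_h(\cR), \qquad dT=0.
\end{equation}
For a matrix $\rho$ over $\power{\OO}{\tau}$, let $\rho_z$ be obtained
by replacing $\pi$ with a variable $z$ in the coefficients, and $\rho_0$
by replacing it with $0$.  Then $T_0$ is invertible over the skew field
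$\laurent{\FF}{\tau}$.

The following construction is the one behind Drinfeld's rigidity lemma
\cite[\S 1]{katz}.  For $\gamma \in \fm_R^h$ put
\[
  \widetilde\gamma(z) := \lim_{k \to \infty} T_z^k(T^{-k}\gamma)
  \in \power{R}{z}^h, \qquad \iota\gamma := \widetilde\gamma(0).
\]
The difference $T_z^k(T_z-T)T^{-k-1}\gamma$ of consecutive terms is
divisible by $(z-\pi)^{p^k}$, and $\power{R}{z} = \power{R}{z-\pi}$.  So
the limit exists and $\widetilde\gamma(\pi)=\gamma$.  The map
$\iota \colon \fm_R^h \to \fm_R^h$ is additive.  Let $D^{(n)}$ denote
the $n$-th Hasse derivative on $L$ with respect to $\pi$.

\begin{lemma} \label{L:iota}
Let $\rho$ be a matrix over $\power{\OO}{\tau}$ with $h$ columns.
\begin{enumerate}
\item[(a)] If $\Psi \in \Mat_h(\power{\OO}{\tau})$ commutes with $T$,
  then $\iota\Psi = \Psi_0\iota$.
\item[(b)] There are matrices $\rho^{[n]}$ over $\cR$ and
  $\rho^{\langle\alpha\rangle}$ over $\laurent{\FF}{\tau}$ such that,
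  for all $\gamma \in \fm_R^h$,
  \[
    \rho_z(\widetilde\gamma)
    = \sum_{n \geq 0} \rho^{[n]}(\gamma)(z-\pi)^n
    = \sum_{\alpha \geq 0}\rho^{\langle\alpha\rangle}(\iota\gamma)z^\alpha.
  \]
  In particular,
  $\rho(\gamma)=\sum_\alpha\pi^\alpha\rho^{\langle\alpha\rangle}(\iota\gamma)$.
\item[(c)] If $\gamma \in T^k\fm^h$ and $n<p^k$, then
  $D^{(n)}(\rho(\gamma)) = \rho^{[n]}(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), note that
\[
  T_0^kT^{-k}\Psi\gamma = T_0^k\Psi T^{-k}\gamma
  \equiv \Psi_0T_0^kT^{-k}\gamma \pmod{\pi^{p^k}}.
\]
For (b), put $\beta = T^{-k}\gamma$, so that
$\rho_z(\widetilde\gamma) = (\rho T^k)_z(\widetilde\beta)$.  We have
$\widetilde\beta \equiv T^{-k}\gamma$ modulo $z-\pi$, and
$\widetilde\beta \equiv T_0^{-k}\iota\gamma$ modulo $z$.  Hence
\begin{align*}
  \rho_z(\widetilde\gamma) &\equiv (\rho T^k)_z(T^{-k}\gamma)
     \pmod{(z-\pi)^{p^k}},\\
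  \rho_z(\widetilde\gamma) &\equiv (\rho T^k)_z(T_0^{-k}\iota\gamma)
     \pmod{z^{p^k}},
\end{align*}
and we read off the coefficients.  In (c) we have $\beta \in \fm^h$, and
it enters $\rho(\gamma) = (\rho T^k)(\beta)$ only through $p^k$-th
powers.  So $D^{(n)}$ acts only on the coefficients of $\rho T^k$, and
the first congruence gives the result.
\end{proof}

\begin{example}
Let $T(\gamma_1,\gamma_2) = (\gamma_1^{p^2},\ \gamma_2^p+\pi\gamma_1^p)$.
Then
\[
  \iota(\gamma_1,\gamma_2) = \Bigl(\gamma_1,\
  \gamma_2 - \sum_{i \geq 0}\pi^{p^i}\gamma_1^{1/p^{i+1}}\Bigr).
\]
So $\iota$ need not send points over $\OO$ to points over $\OO_\infty$,
and Theorem~\ref{T:formal} cannot be applied to their images.
\end{example}

The next proposition shows that the coordinates responsible for this
behavior enter the relevant equations only through additive relations.
We fix an ultrafilter on a set of indices $\nu$, and ``almost all''
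refers to it.  Let $W=(W_1,\dots,W_h)$ be coordinates on $\fm_R^h$.

\begin{proposition} \label{P:descent}
Let $(\gamma_\nu,u_\nu) \in \fm^h \times (\pi^c\fm)^d$.  Suppose that,
for each $k$, almost all $\nu$ satisfy $\gamma_\nu \in T^k\fm^h$ and
$u_\nu \in \power{\FF}{\pi^{p^k}}^d$.  Let $I \subseteq \power{\OO}{W,V}$
be the ideal of series that vanish at almost all $(\gamma_\nu,u_\nu)$.
Then there are matrices $\lambda$ and $\mu$ over $\laurent{\FF}{\tau}$,
the latter with $r$ rows, say, and an ideal
$J \subseteq \power{\OO}{Y_1,\dots,Y_r,V}$, with these properties.
\begin{enumerate}
\item[(a)] For almost all $\nu$, we have $\lambda\iota\gamma_\nu=0$, and
  $(\mu\iota\gamma_\nu,u_\nu)$ is a zero of $J$ in $B(\OO_\infty)$.
\item[(b)] Let $(\gamma,u) \in \fm^h \times (\pi^c\fm)^d$.  If
  $\lambda\iota\gamma=0$ and $(\mu\iota\gamma,u)$ is a zero of $J$, then
  $(\gamma,u)$ is a zero of $I$.
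\end{enumerate}
\end{proposition}

We need two lemmas.  The first plays the role of dividing by the
stabilizer.  For an ideal $I \subseteq \power{\OO}{W,V}$ and
$\rho \in \Mat_{s \times h}(\power{\OO}{\tau})$, put
\[
  I_\rho := \{ f \in \power{\OO}{Y_1,\dots,Y_s,V} : f(\rho(W),V) \in I \}.
\]
We say that $\rho$ \emph{carries} $I$ if these series $f(\rho(W),V)$
generate $I$.  A vector $b \in \OO^s$ is \emph{primitive} if one of its
entries is a unit, and we write
$\partial_b = \sum b_i\,\partial/\partial Y_i$.

\begin{lemma} \label{L:stab}
Every ideal $I$ is carried by a matrix $\rho$ such that
$\partial_bI_\rho \not\subseteq I_\rho$ for all primitive $b$.
\end{lemma}

\begin{proof}
The identity carries $I$.  Choose $\rho$ carrying $I$ with $s \geq 0$
minimal, and suppose that the lemma is false.  We construct additive
polynomials $Y^{(n)} = (Y^{(n)}_1,\dots,Y^{(n)}_s)$ in $Y = Y^{(0)}$
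such that $I_\rho$ is generated by its intersection with
$A_n = \power{\OO}{Y^{(n)},V}$.

Given $Y^{(n)}$, the matrix $Y^{(n)} \circ \rho$ carries $I$.  So
$I_\rho \cap A_n$ is stable under some primitive $\partial_b$, taken in
the coordinates $Y^{(n)}$.  Among the indices $l$ for which $b_l$ is a
unit, choose one that has been chosen most often at earlier steps.  Put
\[
  Y^{(n+1)}_l = (Y^{(n)}_l)^p, \qquad
  Y^{(n+1)}_i = Y^{(n)}_i - (b_i/b_l)Y^{(n)}_l \quad (i \neq l).
\]
Then $A_n$ is free over $A_{n+1}$ on the powers $(Y_l^{(n)})^j$, $j<p$,
and $\partial_b$ kills $A_{n+1}$.  Repeated differentiation shows that
the coefficients, in this basis, of an element of $I_\rho \cap A_n$ lie
in $I_\rho$.  So the construction continues.  By induction and the rule
for choosing $l$, if $i$ has been chosen $j$ times then the reduction of
$Y^{(n)}_i$ modulo $\pi$ has order at least $p^j$ in $Y$.

Let $P \neq \emptyset$ be the set of indices chosen infinitely often,
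and suppose that no others are chosen from step $n_0$ on.  For
$n \geq n_0$, let $\fa_n \subseteq A_{n_0}$ be generated by the
$Y_l^{(n)}$ with $l \in P$.  These ideals decrease, and their
intersection $\fa$ lies in $\pi A_{n_0}$ by the estimate on orders.
Each $A_{n_0}/\fa_n$ is $\OO$-torsion-free, because $A_{n_0}$ is free
over $A_n$.  Hence $\fa=\pi\fa$, so $\fa = 0$.  By compactness, the
$\fa_n$ tend to $0$.

For $i \notin P$, it follows that $Y_i^{(n)}$ converges to an additive
series $Y_i'$, and $Y_i' \equiv Y_i^{(n)} \pmod{\fa_n}$.  The ring
$A_{n_0}$ is a power series ring over $A' = \power{\OO}{Y',V}$ in the
$Y_l^{(n_0)}$, $l \in P$.  Let $\varepsilon \colon A_{n_0} \to A'$ send
these variables to $0$.  For $f \in A_n$ we have
$f \equiv \varepsilon(f) \pmod{\fa_n}$.  The ideal
$I' = I_\rho \cap A_{n_0}$ is generated by elements of $A_n$, so
\[
  I' + \fa_n = \varepsilon(I')A_{n_0} + \fa_n
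  \qquad \text{for all } n \geq n_0.
\]
Since ideals are closed, $I' = \varepsilon(I')A_{n_0}$.  Thus
$Y' \circ \rho$ carries $I$, contrary to the minimality of $s$.
\end{proof}

\begin{lemma} \label{L:fg}
Let $\mathfrak{n}$ be the maximal ideal of a complete Noetherian local
domain that contains $\FF$ and has finite residue field.  Every
$\power{\FF}{\tau}$-submodule $N \subseteq \mathfrak{n}$ of finite rank
is finitely generated.
\end{lemma}

\begin{proof}
The module $\mathfrak{n}$ is torsion-free.  Let $N_0 \subseteq N$ be
free of maximal rank, so that every element of $N$ is sent into $N_0$ by
a power of $\tau$.  The closed sets $\tau^j\mathfrak{n}$ decrease to
$0$.  So, for some $j$, the set $\tau^j\mathfrak{n}$ misses the compact
set $N_0 \setminus \tau N_0$.  Then $\tau^jN \subseteq N_0$, and
$\power{\FF}{\tau}$ is Noetherian.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:descent}]
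Let $L^*$ be the ultrapower of $L$, on which the $D^{(n)}$ act.  Let
$\gamma^*$ and $v^*$ be the classes of $(\gamma_\nu)$ and
$(\pi^{-c}u_\nu)$.  Evaluation embeds $A_0 = \power{\OO}{W,V}/I$ in
$L^*$.  Let $\cF$ be the fraction field of $A_0$, and let $A$ be the
normalization of $A_0$.  The ring $A$ is a complete local domain, finite
over $A_0$.  In the perfect closure of $L^*$, put $\cF' = L_\infty\cF$.
As $\pi$ is not a $p$-th power in $L^*$, the fields $L^*$ and $L_\infty$
are linearly disjoint over $L$.  In particular $\cF' \cap L^* = \cF$.

Since $A_0$ is a complete local domain, $A_0[1/a]$ is regular for some
$a \neq 0$.  Almost all our points are zeros of $I$ and not of $a$, and
we discard the others.  Each remaining point defines a continuous
$\OO$-algebra homomorphism $A \to \OO$, and an element of $A$ that is
killed by all of them is zero.  The completion of $A_0[1/a\pi]$ at one
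of these points is a power series ring over $L$.  So $\cF'$ embeds in
the fraction field of a power series ring over $L_\infty$, and therefore
\begin{equation} \label{E:const}
  \bigcap_e \cF'^{\,p^e} = L_\infty.
\end{equation}

\emph{Step 1: differentials of additive functions.}  Let $E$ be the
$L_\infty$-span of the elements $m(\gamma^*)$, where $m$ is a row vector
over $\cR$.  It is stable under $p$-th powers.  Let
$\delta \colon \cF' \to \Omega_{\cF'}$ be the universal derivation.  It
is $L_\infty$-linear, with kernel $\cF'^{\,p}$.  We claim that
$\delta(E \cap \cF')$ has dimension at most $h$ over $L_\infty$.

Take $\xi_0,\dots,\xi_h \in E \cap \cF'$.  After scaling,
$\xi_i = m_i(\gamma^*)$, where the $m_i$ have order at least $-j$ in
$\tau$, with $j \geq 0$.  Let $k>hj$.  Modulo $\tau^k$, the $(h+1)k$
rows $\tau^lm_i$ with $0 \leq l<k$ lie in an $L_\infty$-space of
dimension $h(k+j)$, so they are dependent.  A row over $\cR$ of order at
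least $k$ takes its value at $\gamma^*$ in $\cF'^{\,p^k}$.  Hence
\[
  \sum_{l<k} \sum_i a_{il}\,\xi_i^{p^l} \in \cF'^{\,p^k}
\]
with $a_{il} \in L_\infty$ not all zero.  Take the least $l$ that
occurs, extract $p^l$-th roots and apply $\delta$.  This gives a
non-trivial relation among the $\delta\xi_i$, and proves the claim.

Fix a basis $\omega_1,\omega_2,\dots$ of $\delta(E \cap \cF')$.  There
is $e_0 \geq 1$ such that it remains independent over
$\cF'^{\,p^{e_0}}$.  Otherwise, take a minimal subset that is dependent
over every $\cF'^{\,p^e}$.  For large $e$ its relation is unique once a
coefficient is normalized to be $1$.  By \eqref{E:const} this relation
has coefficients in $L_\infty$, which is impossible.

\emph{Step 2: bounded inseparability.}  Choose $\rho$ by
Lemma~\ref{L:stab}, and put $y_n = D^{(n)}(\rho(\gamma^*))$.  By
Lemma~\ref{L:iota}(c), $y_n = \rho^{[n]}(\gamma^*)$, so its entries
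$y_{n,i}$ lie in $E$.  Let $e(n) \geq 0$ be least such that
$y_{n,i}^{p^{e(n)}} \in \cF'$ for all $i$.  We claim that $e(n)<e_0$ for
every $n$.

Let $n$ be the first exception and put $e = e(n)$.  Then $n \geq 1$.
For $f \in I_\rho$, apply $D^{(n)}$ to $f(y_0,v^*)=0$.  The Hasse
derivatives of $v^*$ lie in $\cF$, because those of $\pi^cv^*$ of
positive order vanish.  The chain rule therefore gives
\[
  \sum_i \frac{\partial f}{\partial Y_i}(y_0,v^*)\,y_{n,i}
  \in \cF[y_1,\dots,y_{n-1}].
\]
The $p^e$-th power of any element of the ring on the right lies in
$\cF'^{\,p}$.  Hence
\[
  \sum_i \Bigl(\frac{\partial f}{\partial Y_i}(y_0,v^*)\Bigr)^{p^e}
  \delta\bigl(y_{n,i}^{p^e}\bigr) = 0.
\]
Write $\delta(y_{n,i}^{p^e}) = \sum_l b_{il}^{p^e}\omega_l$ with
$b_{il} \in L_\infty$.  The $b_{il}$ are not all zero, by the minimality
of $e$.  As $e \geq e_0$, Step~1 gives
\[
  \sum_i b_{il}\frac{\partial f}{\partial Y_i}(y_0,v^*) = 0
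  \qquad \text{for all } l \text{ and all } f \in I_\rho.
\]
By linear disjointness there is a non-zero vector $b \in L^s$ with the
same property, and we may scale it to be primitive.  Then
$\partial_bI_\rho \subseteq I_\rho$, contrary to the choice of $\rho$.

\emph{Step 3: construction of $\lambda$, $\mu$ and $J$.}  By Step~2,
$y_{n,i}^{p^{e_0}} \in \cF' \cap L^* = \cF$.  Some $p$-power of each
coordinate of $\rho^{[n]}(W)$ lies in $\power{\OO}{W}$, so $y_{n,i}$ is
integral over $A_0$.  Thus all the $y_{n,i}$ lie in the one complete
local ring $A' = A^{1/p^{e_0}}$, and $y_n$ has the value
$\rho^{[n]}(\gamma_\nu)$ at each of our points.  We can therefore expand
\[
  \sum_n y_n(z-\pi)^n = \sum_\alpha \eta_\alpha z^\alpha
  \qquad \text{in } \power{A'}{z}^s.
\]
By Lemma~\ref{L:iota}(b), the value of $\eta_\alpha$ at the point $\nu$
is $\rho^{\langle\alpha\rangle}(\iota\gamma_\nu)$.  So the entries of
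the $\eta_\alpha$ lie in the maximal ideal of $A'$.  Any $h+1$ of them
are dependent over $\power{\FF}{\tau}$, because the corresponding rows
of the $\rho^{\langle\alpha\rangle}$ are.  By Lemma~\ref{L:fg}, finitely
many of these entries generate all the others.

Let $\mu$ be the matrix formed by the corresponding rows.  There are
then matrices $P_\alpha$ over $\power{\FF}{\tau}$ such that
$\rho^{\langle\alpha\rangle}-P_\alpha\mu$ kills every $\iota\gamma_\nu$.
Let the rows of $\lambda$ be a basis for the left
$\laurent{\FF}{\tau}$-span of the rows of all these differences.  Put
$P = \sum_\alpha \pi^\alpha P_\alpha$, a matrix over
$\power{\OO}{\tau}$.  By Lemma~\ref{L:iota}(b),
\[
  \lambda\iota\gamma = 0 \quad \Longrightarrow \quad
  \rho(\gamma) = P(\mu\iota\gamma).
\]
Let $J$ be generated by the series $f(P(Y),V)$ with $f \in I_\rho$.
Part (a) holds, since $\mu\iota\gamma_\nu$ has coordinates in
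$\OO^{1/p^{e_0}}$.  Part (b) holds, since $\rho$ carries $I$.
\end{proof}

\section{Orbits over local fields} \label{S:orbits}

We now express an orbit in terms of the variables $W$ and $U$ of
\S\ref{S:descent}.  The eigenvalues of $d\Phi$ that are algebraic over
$\FF_p$ give rise to $W$.  The others give rise to $U$, by a
linearization in the manner of Skolem's method (cf.\ \cite{gt}).

\begin{proposition} \label{P:orbit}
Let $\Phi$, $x$ and $X$ be as in Theorem~\ref{T:main}.  Up to a finite
set, $\NN$ is a finite union of progressions $n_0+l\NN$, $l \geq 1$, to
each of which are attached a ring $\OO$ as above, a matrix $T$
satisfying \eqref{E:T}, a matrix
$\Psi \in \Mat_h(\power{\OO}{\tau}) \cap \GL_h(\cR)$ commuting with $T$,
a point $\xi \in \fm^h$, and elements $\theta_1,\dots,\theta_d \neq 1$
of $1+\fm$, with the following property.

For each $a \in \ZZ_p$ there are $\xi_a \in \fm^h$, an integer
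$c \geq 0$, a power $Q$ of $p$ with all $\theta_i^Q-1 \in \pi^c\fm$, and
finitely many $f_j \in \power{\OO}{W,V}$ such that, with
\[
  \gamma_n = \Psi^n\xi-\xi_a, \qquad
  u(m) = (\theta_1^m-1,\dots,\theta_d^m-1),
\]
the following hold.
\begin{enumerate}
\item[(a)] For $n \in \NN \cap (a+Q\ZZ_p)$, we have
  $\Phi^{n_0+ln}(x) \in X$ if and only if all the $f_j$ vanish at
  $(\gamma_n,u(n-a))$.
\item[(b)] If $n \geq k$ and $n \equiv a \pmod{p^k}$, then
  $\gamma_n \in T^k\fm^h$.
\item[(c)] If all eigenvalues of $d\Phi$ are algebraic over $\FF_p$,
  then $d=0$.  If none is a root of unity, then $d\Psi=0$ and $\xi_a=0$.
\end{enumerate}
\end{proposition}

\begin{lemma} \label{L:lin}
Let $\Xi \in \Mat_d(\power{\OO}{\tau})$, and suppose that the
eigenvalues $\theta_i$ of $d\Xi$ lie in $1+\fm$ and differ from $1$.
After replacing $L$ by a finite extension and $\Xi$ by some $\Xi^{p^e}$,
there is $E \in \GL_d(\power{L}{\tau})$, convergent near $0$, such that
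$\Xi E = E\Theta$ with
$\Theta = \operatorname{diag}(\theta_1,\dots,\theta_d)$.
\end{lemma}

\begin{proof}
Choose $k_0 \geq 1$ such that $|\theta_i-\theta_j^{p^k}| = |\theta_i-1|$
for all $i,j$ and all $k \geq k_0$.  This persists when $\Xi$ is raised
to a $p$-power.  The units of
$\Mat_d(\power{\overline{L}}{\tau}/(\tau^{k_0}))$ form a connected
linear algebraic group, in which the constant diagonal matrices are a
maximal torus.  Some $\Xi^{p^e}$ is semisimple in this group, hence
conjugate into the torus.  After conjugating by a polynomial in $\tau$
and then by a scalar, we may thus assume
\[
  \Xi = \Theta + \sum_{k \geq k_0} \Xi_k\tau^k, \qquad
  \Xi_k \in \Mat_d(\OO).
\]
We seek $E = 1+\sum_{k \geq k_0}E_k\tau^k$.  The equations to be solved
are
\[
  E_k\Theta^{p^k} - \Theta E_k = \sum_{k_0 \leq i \leq k}\Xi_iE_{k-i}^{(i)},
\]
where $(i)$ raises all entries to the power $p^i$.  They determine the
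$E_k$, and $\|E_k\| \leq C\max_i\|E_{k-i}\|^{p^i}$ with
$C = \max|\theta_i-1|^{-1}$.  By induction $\|E_k\| \leq C^{p^k-1}$, so
$E$ converges near $0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:orbit}]
We may replace $\Phi$ by an iterate, treating the residue classes
separately, and we may replace $x$ by a later point of its orbit.  So we
assume that $d\Phi$ is diagonalizable, and that each eigenvalue is $0$,
$1$ or transcendental over $\FF_p$.

We first arrange that $\Phi^2-\Phi$ is surjective.  The images of its
powers stabilize at a connected smooth subgroup $G$, which is again a
vector group \cite[3.4.7]{spr}.  Replacing $\Phi$ by $\Phi^{p^e}$ and
then $x$ by $\Phi x$, we may assume that $G$ is the image of
$\Phi^2-\Phi$ and that $\Phi x-x \in G$.  Since $\Phi-1$ is surjective
on $G$, we can write $x=x'+x''$ with $x' \in G$ and $\Phi x''=x''$.  We
replace $\Ga^g$, $x$ and $X$ by $G$, $x'$ and $(X-x'') \cap G$.  This
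introduces no new eigenvalues.

Now no non-zero row over $K\{\tau\}$ annihilates $\Phi^2-\Phi$.  This
matrix is therefore invertible over the skew field of fractions of
$K\{\tau\}$, and so over $\laurent{K}{\tau}$.  Truncating the inverse,
we find $k$ and $T' \in \Mat_g(K\{\tau\})$ with
\begin{equation} \label{E:inv}
  T'(\Phi^2-\Phi) \equiv \tau^k \pmod{\tau^{k+1}}.
\end{equation}
Let $\Lambda \subseteq K$ be a finitely generated ring over which
$\Phi$, $T'$, $x$ and equations for $X$ are defined.  We take it to
contain $\theta$ and $(\theta^2-\theta)^{-1}$ for each transcendental
eigenvalue $\theta$.  Complete $\Lambda$ at a smooth closed point, and
send local parameters from $\Lambda$ to algebraically independent
elements of $\pi\power{\FF}{\pi}$.  The resulting map $\Lambda \to \OO$
preserves the transcendence degree, so it is injective.  By
\eqref{E:inv}, $\Phi^2-\Phi$ has a left inverse over $\cR$.  It is
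two-sided, because $\cR$ lies in a skew field.

In the profinite ring $\Mat_g(\power{\OO}{\tau})$, the sequence
$(\Phi^2-\Phi)^{n!}$ converges to an idempotent that commutes with
$\Phi$.  Projective modules over the local ring $\power{\OO}{\tau}$ are
free.  So there is $H \in \GL_g(\power{\OO}{\tau})$ with
\[
  H^{-1}\Phi H = \begin{pmatrix} \Phi_1 & 0 \\ 0 & \Phi_2 \end{pmatrix},
\]
where $\Phi_1^2-\Phi_1$ is a unit and $T := \Phi_2^2-\Phi_2$ is
topologically nilpotent.  Let $d$ and $h$ be the sizes of the blocks.
By the choice of $\Lambda$, the eigenvalues of $d\Phi_1$ are the
transcendental ones, and those of $d\Phi_2$ lie in $\{0,1\}$.  As
$d\Phi_2$ is diagonalizable, $T$ satisfies \eqref{E:T}.

The orbit of $x$ modulo $\pi$ is finite, and we may assume that it is
periodic.  Choose a multiple $l$ of the period such that, after
extending $L$, the conclusion of Lemma~\ref{L:lin} holds for
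$\Xi = \Phi_1^l$, with eigenvalues $\theta_i \in 1+\fm$.  Put
$\Psi = \Phi_2^l$.  Both $\Phi_2$ and $\Phi_2-1$ are invertible over
$\cR$.  So is $\Psi-1$, since $t^l-1$ is a power of $t-1$ times a
polynomial that vanishes at neither $0$ nor $1$.

Fix $n_0 < l$ and put $x_n = \Phi^{n_0+ln}(x)$.  Write
$x_1-x_0 = H(y_1,y_2)$ with $(y_1,y_2) \in \fm^d \times \fm^h$.  After a
further finite extension, $\xi := (\Psi-1)^{-1}y_2$ lies in $\fm^h$.
Then
\begin{equation} \label{E:xn}
  x_n = x_0 + H(\sigma_n,\ \Psi^n\xi-\xi), \qquad
  \sigma_n := \sum_{i<n}\Xi^iy_1.
\end{equation}
The class of $t^{ln}$ in $\FF_p[t]/(t^2-t)^k$ is the same for all
$n \geq k$ with $n \equiv a \pmod{p^k}$.  So $\Psi^n\xi$ has a limit
$\xi_a$ as $n \to \infty$ with $n \to a$ in $\ZZ_p$.  Part (b) follows
because $T^k\fm^h$ is compact, and (c) is clear from the construction.

Since $\Xi-1$ is topologically nilpotent, the binomial expansion extends
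$\Xi^n$ and $\sigma_n$ continuously to $n \in \ZZ_p$, and
$\sigma_{a+m} = \sigma_a+\Xi^a\sigma_m$.  Take a small polydisc on which
$E$ converges with values in $\fm^d$.  Its image is a neighborhood of
$0$.  So $\sigma_{Q_0} = E(\zeta)$ for some power $Q_0$ of $p$ and some
$\zeta$ in the polydisc.  Summing a geometric series gives
\[
  \sigma_m = E\bigl((\Theta^m-1)(\Theta^{Q_0}-1)^{-1}\zeta\bigr),
  \qquad m \in Q_0\ZZ_p.
\]
This is a convergent power series in $u(m)$ with no constant term.  For
large $c$ its coordinates lie in $\power{\OO}{V}$.  Choose such a $c$,
and then $Q \geq Q_0$ with all $\theta_i^Q-1 \in \pi^c\fm$.
Substituting \eqref{E:xn} into the equations of $X$ gives (a).
\end{proof}

\section{Return sets} \label{S:return}

We begin with some elementary facts.  For rational $c$, the fractional
part of $cq^k$ is eventually periodic in $k$.  Hence the integer values
of the right side of \eqref{E:pset} form a $p$-normal subset of $\ZZ$.
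The $p$-normal subsets of $\NN$ are thus, up to finite sets, the
intersections of $\NN$ with $p$-normal subsets of $\ZZ$, in agreement
with \cite{der}.  They are closed under finite intersections
\cite[Lem.~9.5]{der}.  Both this class and the class of sets in
Theorem~\ref{T:main}(a) are preserved by $n \mapsto n_0+ln$.  So we may
fix one progression in Proposition~\ref{P:orbit} and work with
\[
  S = \{ n \in \NN : \Phi^{n_0+ln}(x) \in X \}.
\]

It is enough to show that every non-principal ultrafilter $\cU$ on $\NN$
with $S \in \cU$ contains a subset of $S$ of the required type.  For if
finitely many such subsets never cover $S$ up to a finite set, then
their complements in $S$ all belong to one non-principal ultrafilter.

\begin{proof}[Proof of Theorem~\ref{T:main}(a) and (b)]
Fix $\cU$, and let $a \in \ZZ_p$ be the limit of $n$ along $\cU$.  By
Proposition~\ref{P:orbit}(b), we can apply Proposition~\ref{P:descent}
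to the points $(\gamma_n,u(n-a))$ with $n \in S \cap (a+Q\ZZ_p)$.  We
obtain $\lambda$, $\mu$ and $J$.  Let $Z$ be the zero set of $J$, and
put
\[
  w_n := \iota\gamma_n = \Psi_0^n\,\iota\xi - \iota\xi_a, \qquad
  z_n := (\mu w_n,\ u(n-a)).
\]
The $f_j$ lie in $I$.  So, for every $n \in \NN \cap (a+Q\ZZ_p)$,
\begin{equation} \label{E:suff}
  \lambda w_n = 0 \ \text{ and } \ z_n \in Z
  \quad \Longrightarrow \quad n \in S.
\end{equation}
For almost all $n$ both conditions on the left hold, and
$z_n \in B(\OO_\infty)$.

Write $q=p^f$, and identify $F$ with $\tau^f$ on the additive
coordinates.  The skew field $\laurent{\FF}{\tau}$ has finite dimension
over its center $\kappa = \laurent{\FF_p}{F}$.  Thus
\[
  \cL := \Mat_h(\power{\FF}{\tau})\,\iota\xi + \power{\FF_p}{F}\,\iota\xi_a
\]
is a finitely generated $\power{\FF_p}{F}$-module, and it contains $w_n$
for all $n \in \NN$.  Let $M$ be its $\kappa$-span.  Let $M'$ be the
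subspace of those $w \in M$ for which $\lambda w=0$ and $\mu w$ has
coordinates in $\OO_\infty$.  Put
\[
  \Gamma_+ = \mu(\cL \cap M'), \qquad \Gamma_\times = u(Q\ZZ_p), \qquad
  \Gamma = \Gamma_+ \times \Gamma_\times.
\]
The map $u$ is a homomorphism with $Fu(m)=u(qm)$, and it is injective if
$d>0$.  As $\Gamma_+$ is finitely generated, $\Gamma$ lies in some
$B(\OO^{1/p^e})$.  We apply Theorem~\ref{T:formal} over $\OO^{1/p^e}$.
Almost all $z_n$ lie in $Z \cap \Gamma$, and hence in a single $F$-set
\eqref{E:Fset} contained in $Z$.

For each such $n$ choose exponents $k_i(n)$.  Along $\cU$, each $k_i$
and each difference $k_i-k_j$ is constant or tends to $\pm\infty$.  We
absorb the terms with constant exponent into $b_0$, and we merge terms
whose exponents have constant difference.  This only shrinks the
$F$-set.  So we may assume that
\begin{equation} \label{E:gaps}
  k_1(n),\quad k_2(n)-k_1(n),\quad \dots,\quad k_s(n)-k_{s-1}(n)
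  \ \longrightarrow\ \infty
\end{equation}
along $\cU$.  Write $b_i = (\mu m_i,u(c_i))$ with $m_i \in M'$ and
$c_i \in Q\ZZ_p$.  There are two cases.

\emph{Case 1: $d=0$ or $\Delta \not\subseteq \Gamma_+$.}  Since $p$
kills $\Gamma_+$, the group $p\Delta$ is an open subgroup of
$\Gamma_\times$.  By Lemma~\ref{L:release} we may replace $\Delta$ by
$\Delta+\Gamma_\times$.  Then $\Delta = \Delta_+ \times \Gamma_\times$
with $\Delta_+ \subseteq \Gamma_+$, and we may take all $c_i$ to be $0$.

\emph{Case 2: $d>0$ and $\Delta \subseteq \Gamma_+$.}  Put
$\Delta_+=\Delta$.  For almost all $n$, the exponents $k_i=k_i(n)$
satisfy
\begin{equation} \label{E:digits}
  n = (a+c_0) + c_1q^{k_1} + \dots + c_sq^{k_s}.
\end{equation}
Apply to this equation any $\QQ$-linear form $\QQ_p \to \QQ$ that kills
$\QQ$.  By \eqref{E:gaps}, the form kills each coefficient.  Hence
$a+c_0,c_1,\dots,c_s$ are rational.

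In both cases let $M'' = \{ w \in M' : \mu w \in \kappa\Delta_+ \}$, and
let $\cN$ be the set of $(n,k) \in \ZZ^{1+s}$ with
\begin{equation} \label{E:N}
  \Psi_0^n\,\iota\xi - \iota\xi_a \equiv
  m_0 + F^{k_1}m_1 + \dots + F^{k_s}m_s \pmod{M''}.
\end{equation}
The matrix $\Psi_0$ is a unit of a finite-dimensional $\kappa$-algebra.
So the coordinates of each term in a basis of $M/M''$ are linear
recurrences, and $\cN$ is $p$-normal by Theorem~\ref{T:DM}.  For almost
all $n$ we have $(n,k(n)) \in \cN$.

Conversely, we have the following.
\begin{itemize}
\item[$(*)$] Let $n \in \NN \cap (a+Q\ZZ_p)$ and $(n,k) \in \cN$, with
  $k_i \geq 0$ whenever $c_i \neq 0$.  In Case~2 assume also
  \eqref{E:digits}.  Then $n \in S$.
\end{itemize}
Indeed, \eqref{E:N} gives $w_n \in M'$, so $\lambda w_n=0$.  Moreover
\[
  z_n \in b_0 + F^{k_1}b_1 + \dots + F^{k_s}b_s + \Delta + \kappa\Delta_+.
\]
Here $\kappa\Delta_+ = \bigcup_j F^{-j}\Delta_+$, and negative powers of
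$F$ are applied only to points of $\Gamma_+$.  Repeated use of
Lemma~\ref{L:release} gives $z_n \in Z$, and \eqref{E:suff} applies.

In Case~1, project $\cN$ to its first coordinate and intersect with
$\NN \cap (a+Q\ZZ_p)$.  This gives a $p$-normal set, which belongs to
$\cU$ and lies in $S$ by $(*)$.  In Case~2, note that \eqref{E:digits}
with $k \in \NN^s$ forces $n \in a+Q\ZZ_p$.  So the constrained $p$-set
defined by \eqref{E:digits} and $\cN$ lies in $S$, and it belongs to
$\cU$.  This proves (a).  Under the hypothesis of (b) we have $d=0$, so
only Case~1 occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(c)]
We keep the notation above, and need only consider Case~2.  Now
$\xi_a=0$ and $d\Psi=0$, so $w_n \in F^{\lfloor n/f \rfloor}\cL$.

Put $k_0=0$ and fix a norm on $M/M''$.  By \eqref{E:gaps}, for almost
all $n$ the norm of the right side of \eqref{E:N} is that of its first
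term not in $M''$, if there is one.  It follows that
\[
  m_i \notin M'' \quad \Longrightarrow \quad k_i(n) \geq n/f - O(1).
\]
In \eqref{E:digits} it is the last non-zero term that dominates, for the
real absolute value.  Thus, for $i \geq 1$,
\[
  c_i \neq 0 \quad \Longrightarrow \quad k_i(n) \leq \log_q n + O(1).
\]
So no $i \geq 1$ has both properties.  In other words, \eqref{E:digits}
and \eqref{E:N} involve disjoint sets of exponents, and these can be
chosen independently.  By $(*)$, the set $S$ contains the intersection
of the $p$-set defined by \eqref{E:digits} with the projection of $\cN$
to its first coordinate.  This intersection is $p$-normal and belongs to
$\cU$.
\end{proof}

\section{Examples and remarks} \label{S:ex}

Let $\theta \in K$ be transcendental over $\FF_p$.

\begin{example}
Arithmetic progressions alone do not suffice in (b) or in (c) of
Theorem~\ref{T:main}.  For (b), take
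$\Phi = \operatorname{diag}(1+\tau,\tau)$, $x=(\theta,\theta)$ and
$X \colon x_1=x_2+\theta$.  For (c), take the standard example
$\Phi = \operatorname{diag}(1+\theta,\theta)$, $x=(1,1)$ and
$X \colon x_1=x_2+1$.  In both, the return set consists of the powers of
$p$.
\end{example}

\begin{example} \label{Ex:tower}
Iterated exponentials in return sets were found by Gao and Yang
\cite[\S 6]{gy}.  We give an example of this kind on a vector group, to
show that Theorem~\ref{T:main}(a) fails without the constraints.  Let
\[
  \Phi = \operatorname{diag}(1+\theta,\ \theta,\ 1+\tau,\ 1+\tau,\
  \tau,\ \tau), \qquad
  x = (1,1,\theta,\theta^{-1},\theta,\theta^{-1}).
\]
Put $y = x_3-x_5-\theta$ and $y' = x_4-x_6-\theta^{-1}$.  Let $X$ be
defined by the resultant in $t$ of
\[
  t^2-(x_1-x_2-1)t+x_2 \qquad \text{and} \qquad y't^2-yy't+y.
\]
Evaluate at $\Phi^n(x)$, where $n=p^a+p^b$ and $a \neq b$.  The first
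polynomial has the roots $\tau^a(\theta)$ and $\tau^b(\theta)$.  The
second has $y' \neq 0$ and the roots $\tau^{p^a}(\theta)$ and
$\tau^{p^b}(\theta)$.  So $n$ is in the return set $S$ exactly when
$a=p^b$ or $b=p^a$.

The intersection of $S$ with the $p$-set
$\{p^a+p^b : a \text{ odd},\ b \text{ even}\}$ is therefore infinite,
but has only $O(\log\log N)$ elements below $N$.  An infinite $p$-normal
set has $\gg \log N$ such elements.  Hence $S$ is not $p$-normal.
\end{example}

\begin{remark}
Theorem~\ref{T:main} also holds for the maps $x \mapsto \Phi(x)+b$, with
the same conditions on $d\Phi$.  Such a map is the restriction of
$(x,y) \mapsto (\Phi(x)+by,\ y)$ to $y=1$.  For this larger endomorphism
the group $G$ in the proof of Proposition~\ref{P:orbit} lies in $y=0$,
so the added eigenvalue $1$ plays no part.
\end{remark}

\begin{remark}
Theorem~\ref{T:DM} is effective, but our arguments use compactness and
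the Noetherian property.  They do not give an algorithm for computing
$S(\Phi,x,X)$.
\end{remark}

\end{document}
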